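# Simultaneous diagonalization beyond rank 2n with a bounded number of slices

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polynomial-time algorithm is given for decomposing $n\times n\times q$ tensors whose rank is an arbitrarily large multiple of $n$ while the number of slices $q$ stays bounded. Earlier guarantees for bounded $q$ stop below rank $2n$. The first two factor matrices are Gaussian, and the third may be any well-spread matrix. When it is also random, rank $cn(q/\log q)^{1/4}$ is reached. The slices are converted into simultaneously diagonalizable square matrices by a spectral estimate and a linearly convergent sequence of convex programs. An application recovers many more shocks than variables from a bounded number of volatility regimes.

## 1 Introduction

Recovering latent components from a few matrices is a basic task in statistics and computation. One observes $n\times n$ matrices $T_1,\dots,T_q$, the slices of a tensor, each a different linear combination of the same $r$ rank-one matrices. When $r\le n$, the standard solution is simultaneous diagonalization (Harshman 1970; Leurgans, Ross and Abel 1993). In econometrics the slices are the covariance matrices of volatility regimes, and the components are the impact effects of shocks (Rigobon 2003; Lanne, Lütkepohl and Maciejowska 2010). The method does not apply when $r>n$, and finding efficient algorithms in that range was posed as an open problem by Bhaskara, Charikar, Moitra and Vijayaraghavan (2014). Counting parameters leaves room for ranks up to about $qn/2$ when $q$ is small. Yet for bounded $q$, no polynomial-time algorithm has, to our knowledge, been shown to reach rank $2n$, even with random components.

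This paper removes the limit $2n$ for random components. For every $\kappa\ge 2$, we show that a random tensor of rank $\kappa n$ with $O(\kappa^4\log\kappa)$ slices can be decomposed to accuracy $\varepsilon$ in time polynomial in $n$ and $\log(1/\varepsilon)$. The number of slices does not grow with $n$, and the degree of the polynomial does not depend on $\kappa$. Only two of the three factor matrices need to be random, and inverse polynomial errors in the input are tolerated.

Our last step uses simultaneous diagonalization, as in the identification argument of Virolainen (2020) for structural Gaussian mixture vector autoregressions. There, the impact vectors are the common eigenvectors of the ratios of the regime covariance matrices. They are unique when no two shocks share all their eigenvalues. Shocks with tied eigenvalues can be mixed with each other, and additional linear restrictions are used to exclude the mixing. Both parts of this argument have analogues here. The slices are converted into $r\times r$ matrices, whose ratios have the components as eigenvectors. With bounded $q$, approximate ties cannot be avoided. We show that they allow only a restricted kind of mixing, and that the slices themselves supply linear restrictions that exclude it.

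The best earlier results for few slices are algebraic. Koiran (2025) reaches rank $4n/3$ with four slices, using the commuting extensions of Strassen (1983). Kothari, Moitra and Wein (2025) reach $(2-\epsilon)n$ with Koszul–Young flattenings. They prove that flattenings of that type cannot pass $2n$, and they note that commuting extensions appear to break down at the same point. Sivan (2026) gives an algorithm under Kruskal's condition, which here requires $r\le n+q/2-1$. The methods of De Lathauwer (2006) and Johnston, Lovitz and Vijayaraghavan (2023) reach higher ranks but need $q\ge r$. These results cover generic components, whereas ours requires two random factors.

For random $n\times n\times n$ tensors, any constant multiple of $n$ was reached by Anandkumar, Ge and Janzamin (2014). Later work reaches $n^{3/2}$ up to logarithmic factors (Ge and Ma 2015; Ma, Shi and Steurer 2016; Kivva and Potechin 2020; Ding et al. 2022). Those analyses use the near orthogonality of the components in all three modes. This fails for bounded $q$, because many vectors in $\mathbb R^q$ necessarily include nearly parallel pairs. We borrow from this literature the contraction of two copies of the tensor, which serves as our initial estimate. Completing a moment matrix without raising its rank is also a known approach to decomposition (Brachat, Comon, Mourrain and Tsigaridas 2010). Our contribution is to show that the part of the completion that matters is well conditioned, however close the ties are, and that it can be computed efficiently.

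Section 2 defines the model and states the main result. Section 3 develops the method, Section 4 applies it to heteroskedastic models and commuting extensions, and Section 5 summarizes. The appendices contain the proofs and the algorithm.

## 2 The tensor model

Let $q\le n\le r$ and $\kappa=r/n$. The slices are

$$
T_t=\sum_{i=1}^r\sigma_i\lambda_{ti}\,a_ib_i'=A\Sigma\Lambda_tB',\qquad t=1,\dots,q. \tag{2.1}
$$

Here $A$ and $B$ are $n\times r$ with columns $a_i$ and $b_i$, $\Sigma=\operatorname{diag}(\sigma_i)$, and $\Lambda_t=\operatorname{diag}(\lambda_{t1},\dots,\lambda_{tr})$. We call $\lambda_i=(\lambda_{1i},\dots,\lambda_{qi})'$ the *profile* of component $i$. The aim is to recover the terms $\sigma_i\lambda_i\otimes a_i\otimes b_i$ up to ordering.

We write $|\cdot|$ for the Euclidean or Frobenius norm and $\|\cdot\|$ for the operator norm. The letters $c$ and $C$ denote positive absolute constants, and $x\lesssim y$ means $x\le Cy$. Running time counts real arithmetic operations, including the standard matrix factorizations.

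**Assumption 1.** *The profiles are fixed unit vectors, the weights $\sigma_i\in[1/2,1]$ are fixed, and the vectors $a_i,b_i$ are independent $N(0,I_n/n)$.*

The profiles must not concentrate near a few directions. We measure this by a single parameter $\theta$.

**Assumption 2.** *We have $\|\sum_i\lambda_i\lambda_i'\|\le\theta^2r$, and each set $J_i=\{j:|\lambda_i'\lambda_j|>\theta\}$ has at most $\theta^2r$ elements.*

We call the members of $J_i$ the *neighbours* of $i$. A component may have a constant fraction of all components as neighbours. Uniqueness of the individual terms also requires that no two profiles be parallel, as in Assumption 1 of Virolainen (2020).

**Assumption 3.** *For some $\delta\in(0,1)$, we have $|\lambda_i\pm\lambda_j|\ge\delta$ for all $i\ne j$.*

The next lemma gives a deterministic and a random class of admissible profiles.

**Lemma 1.** *(i) If unit vectors satisfy $\|\sum_i\lambda_i\lambda_i'\|\le Hr/q$ for some $H\le q$, then Assumption 2 holds with $\theta=(H/q)^{1/4}$. (ii) If $q\ge3$ and the profiles are independent and uniform on the unit sphere, then with probability $1-O(1/r)$ Assumptions 2 and 3 hold with $\theta=C\sqrt{(\log q)/q}$ and $\delta=r^{-3}$.*

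Our main result is the following.

**Proposition 1.** *There are absolute constants $c_0,C,n_0$ with the following property. Let $n\ge n_0$, let Assumptions 1–3 hold, and suppose that*

$$
\kappa^2\theta\le c_0. \tag{2.2}
$$

*Let $\varepsilon\in(0,1)$, and let the slices be observed with an arbitrary error of total Frobenius norm at most $\varepsilon(\delta/n)^C$. Given $r$, $\delta$ and $\varepsilon$, the algorithm of Appendix B runs in time polynomial in $n$ and $\log(1/(\varepsilon\delta))$. With probability at least $1-C/n$, it returns $r$ rank-one tensors that, after reordering, are each within $\varepsilon$ of $\sigma_i\lambda_i\otimes a_i\otimes b_i$.*

By Lemma 1, random profiles allow every rank

$$
n\le r\le cn\,(q/\log q)^{1/4}, \tag{2.3}
$$

and arbitrary distinct profiles as in Lemma 1(i) allow $n\le r\le cn(q/H)^{1/8}$. Some polynomial dependence of $q$ on $\kappa$ is unavoidable. The slices have $qn^2$ entries and the terms have $r(2n+q-2)$ parameters, so identification requires $q\ge2\kappa$.

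## 3 Recovery of the components

Assumption 2 remains true when $\theta$ is increased, so we set $\theta=c_0/\kappa^2$ from now on. The statements of this section hold under Assumptions 1 and 2, on an event $\mathcal E$ of probability at least $1-\exp(-n^{1/5})$ that is defined in Appendix A.2.

### 3.1 The lifted setup

Stack the slices on top of each other to form the $qn\times n$ matrix

$$
\mathbf T=\Phi\Sigma B',\qquad \Phi=[\phi_1,\dots,\phi_r],\quad \phi_i=\lambda_i\otimes a_i.
$$

Let $\Pi$ be the orthogonal projector onto the range of $\Phi$, and let $\Pi^\perp=I-\Pi$. The range has dimension $r$, but the columns of $\mathbf T$ reveal only $n$ of these dimensions. The main task is to find the others.

For a $qn\times qn$ matrix $M$ with $n\times n$ blocks $M_{st}$, define the block transpose $M^\Gamma$ by $(M^\Gamma)_{st}=M_{ts}$. The unobserved matrix

$$
M_*=\Phi\Sigma^2\Phi'
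$$

is symmetric, satisfies $M_*^\Gamma=M_*$, and has the same range as $\Phi$. We estimate it by $\hat M=(\mathbf T\mathbf T')^\Gamma$, whose $(s,t)$ block is $T_tT_s'$.

**Lemma 2.** *The singular values of $\Phi$ lie in $[0.9,1.1]$, and $\|\hat M-M_*\|\lesssim\theta\kappa^{3/2}$.*

The bound contains no factor $\log n$, which is essential when $q$ is bounded. It is small, but it does not tend to zero with $n$. It is thus much larger than the distances between the closest profiles, and $\hat M$ must be refined before any eigenvalues can be separated.

### 3.2 Identification of the lifted subspace

Consider perturbing $M_*$ by a symmetric matrix $\Delta=\Delta^\Gamma$. To first order, the rank is preserved if $\Pi^\perp\Delta\Pi^\perp=0$. The resulting movement of the range is described by

$$
X=\Pi^\perp\Delta\,\Phi(\Phi'\Phi)^{-1}, \tag{3.1}
$$

and the range continues to contain the columns of $\mathbf T$ if $X\Sigma^{-1}B'=0$.

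The first condition alone does not prevent movement. One may move each $a_i$, and one may split tied profiles along any mixture of the tied components. We show that, up to a small error, the $i$th column of $X$ must then have the form

$$
\lambda_i\otimes u+\sum_{j\in J_i}\mu_j\otimes a_j,\qquad u\in\mathbb R^n,\ \mu_j\in\mathbb R^q. \tag{3.2}
$$

The second condition is a system of linear restrictions that excludes these movements. Together they give the following estimate, which does not involve the separation $\delta$.

**Proposition 2.** *For every symmetric $\Delta$ with $\Delta^\Gamma=\Delta$, the matrix (3.1) satisfies*

$$
|X|\lesssim\sqrt\kappa\,|\Pi^\perp\Delta\Pi^\perp|+|X\Sigma^{-1}B'|.
$$

Only the range is identified, and not $M_*$ itself. Indeed, reweighting the terms of $M_*$ preserves both conditions.

### 3.3 Computation of the lifted subspace

Suppose we observe $\tilde{\mathbf T}$ with $|\tilde{\mathbf T}-\mathbf T|\le\eta\le1/n$, and let $\hat M$ now be computed from $\tilde{\mathbf T}$. Let $\hat\Pi$ project onto its $r$ leading eigenvectors. Call a $qn\times qn$ matrix *admissible* if it has the form

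$$
K=\hat\Pi^\perp+\hat\Pi^\perp L\hat\Pi
$$

for some $L$. The kernel of an admissible matrix has dimension $r$, and it represents our estimate of the range of $\Phi$.

We seek $K$ and $M=M^\Gamma$ with $KM=0$ and $K\mathbf T=0$. The first equation is bilinear, so we linearize it at the current $K$ and at $\hat M$. Let $\gamma=c_1/\sqrt\kappa$, where $c_1$ is a small absolute constant and $c_0$ is chosen small relative to $c_1$. Starting from $K_0=\hat\Pi^\perp$, obtain $K_{j+1}$ by solving

$$
\begin{aligned}
\text{minimize}\quad&\big|K_j(M-\hat M)+K\hat M\big|+\kappa^{-1/2}\big|K\tilde{\mathbf T}\big|\\
\text{subject to}\quad&K\text{ admissible},\quad |K-\hat\Pi^\perp|\le\sqrt r,\\
&M=M'=M^\Gamma,\quad\|M-\hat M\|\le\gamma .
\end{aligned} \tag{3.3}
$$

This is a convex program. The operator norm constraint makes the linearization error a small multiple of the current error in $K$, even though $M$ need not converge.

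**Proposition 3.** *There is a unique admissible $K_*$ with $K_*\Phi=0$. If (3.3) is solved up to an additive error $\eta$, then*

$$
|K_{j+1}-K_*|\le\tfrac12|K_j-K_*|+C\sqrt\kappa\,\eta .
$$

### 3.4 Identification of the components

Let the columns of $E$ form an orthonormal basis of the range of $\Phi$. Then $E=\Phi R$ for an invertible $R$, and the $n\times r$ blocks of $E$ are $E_t=A\Lambda_tR$. Define the linear map

$$
\mathcal P(x_1,\dots,x_q)=(E_sx_t-E_tx_s)_{s,t\le q},\qquad x_t\in\mathbb R^r. \tag{3.4}
$$

Its kernel provides the square system that we need.

**Lemma 3.** *The kernel of $\mathcal P$ has dimension $r$, and the nonzero singular values of $\mathcal P$ are at least $c$. Write an orthonormal basis of the kernel as the columns of a $qr\times r$ matrix with blocks $Q_1,\dots,Q_q$. Then*

$$
Q_t=R^{-1}\Lambda_tS,\qquad t=1,\dots,q,
$$

*where the singular values of $R$ and $S$ lie in $[c,C]$.*

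For $g\in\mathbb R^q$, let $Q(g)=\sum_tg_tQ_t$. If no $h'\lambda_i$ vanishes, then

$$
Q(g)Q(h)^{-1}=R^{-1}\operatorname{diag}\!\left(\frac{g'\lambda_i}{h'\lambda_i}\right)R. \tag{3.5}
$$

This matrix plays the part of the covariance ratio in Lemma 1 of Virolainen (2020). Under Assumption 3, its eigenvalues are distinct for almost all $g$ and $h$. Its eigenvectors are then the columns of $R^{-1}$, which $E$ maps to the vectors $\phi_i$. The remaining factor is obtained from $\mathbf T=\Phi\Sigma B'$ by least squares.

## 4 Application to heteroskedastic models

Consider $d$ observed variables driven by $r>d$ uncorrelated shocks through a $d\times r$ impact matrix $W$ with columns $w_i$. Shock $i$ has variance one in regime $0$ and variance $1+\tau\sigma_i\lambda_{ti}$ in regime $t$, where $\tau\in(0,1)$ is a known scale. The covariance matrices satisfy

$$
\Omega_0=WW',\qquad(\Omega_t-\Omega_0)/\tau=W\Sigma\Lambda_tW'. \tag{4.1}
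$$

A related problem comes from cubature. Degani, Schiff and Tannor (2005) ask how to extend given symmetric $d\times d$ matrices to commuting symmetric matrices of a larger size $r$. If the given matrices are compressions of a commuting tuple, they can be written as $V'\Sigma\Lambda_tV$, where $V$ is $r\times d$ with orthonormal columns.

**Proposition 4.** *Let $n=\lfloor d/2\rfloor$ and $r>d$, and let the profiles and weights satisfy the conditions of Proposition 1. With probability $1-O(1/n)$, each of the following tasks can be performed to accuracy $\varepsilon$ in time polynomial in $n$ and $\log(1/(\varepsilon\delta))$.*

1. *If $W$ has independent $N(0,1/n)$ entries, recover all pairs $(\pm w_i,\sigma_i\lambda_i)$ from the matrices (4.1).*
2. *If $V$ is uniformly distributed, compute a commuting symmetric extension of size $r$ from the matrices $V'\Sigma\Lambda_tV$.*

Thus, for any fixed ratio of shocks to variables, a fixed number of regimes suffices to compute the impact matrix up to the ordering and signs of its columns.

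## 5 Summary

We showed that rank $2n$ is not a computational limit for tensors with a bounded number of slices and two random factor matrices. The range of the lifted components is well identified even in the presence of ties, and it can be computed at a linear rate. Simultaneous diagonalization then yields the components. The same method handles heteroskedastic models with more shocks than variables and symmetric commuting extensions of random compressions.

Two questions are not settled here. The randomness of $A$ and $B$ is used throughout, so the limit $2n$ stands for generic components. Also, the exponent $1/4$ in (2.3) is probably not optimal, since the known results for $q=n$ suggest $1/2$.

## Appendix A Proofs

Implied constants do not depend on $c_0$ or $c_1$, provided these are small enough. We fix $c_1$ first, then $c_0$, and then $n_0$.

### A.1 Proof of Lemma 1

In (i), $|J_i|\theta^2\le\sum_j(\lambda_i'\lambda_j)^2\le Hr/q=\theta^4r$. Since $\theta\le1$, both parts of Assumption 2 follow.

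In (ii), the vectors $\sqrt q\lambda_i$ are isotropic and sub-Gaussian, and $r\ge q$. Hence $\|\sum_i\lambda_i\lambda_i'\|\lesssim r/q$ with probability $1-2e^{-r}$ (Vershynin 2018, Theorem 4.6.1). Given $\lambda_i$, each $j\ne i$ belongs to $J_i$ independently with probability at most $2e^{-q\theta^2/2}$, which is at most $\theta^2/20$ when $C$ is large. By the Chernoff bound, $|J_i|>\theta^2r$ has probability at most $2^{-\theta^2r/2}$. This is at most $r^{-2}$, because $(\log q)/q\ge(\log r)/r$. Finally, $\min_\pm|\lambda_i\pm\lambda_j|<\delta$ has probability $O(\delta)$. Union bounds over $i$ and over pairs complete the proof. ∎

### A.2 The event $\mathcal E$ and proof of Lemma 2

The random matrix estimates come from one comparison. Its proof combines the operator bound of Buchholz (2001) with a comparison of moments in the manner of Haagerup and Thorbjørnsen (1999) and Bandeira and van Handel (2016).

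**Lemma 4.** *Let $g_1,\dots,g_r$ be independent $N(0,I_n/n)$. Let $C_1,\dots,C_r$ be fixed matrices with $D$ rows such that $\|C_i\|\le1$ and $\|\sum_iC_iC_i'\|\le m$, where $m\ge1$ is an integer with $\log D\le m\le n$. With probability at least $1-e^{-m}$, the block matrix*

$$
Y=\big((g_i'g_j-1_{i=j})\,C_i'C_j\big)_{i,j}
$$

*satisfies $\|Y\|\lesssim\sqrt{m/n}$.*

*Proof.* Put $P_i=C_iC_i'$. With cyclic indices,

$$
\operatorname{tr}Y^{2m}=\sum_{i_1,\dots,i_{2m}}\ \prod_{k=1}^{2m}\big(g_{i_k}'g_{i_{k+1}}-1_{i_k=i_{k+1}}\big)\operatorname{tr}(P_{i_1}\cdots P_{i_{2m}}).
$$

By Wick's formula, the expectation of the product is a sum over pairings of its $4m$ Gaussian vectors in which no factor is paired with itself. Each pairing contributes a positive power-of-$n$ coefficient, times the indicator that $(i_k)$ is constant on the classes of a certain partition of the positions. Suppose this partition has $v$ classes. We claim that the sum of $P_{i_1}\cdots P_{i_{2m}}$ over all such $(i_k)$ has norm at most $m^v$.

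Attach to each class an auxiliary space with orthonormal basis $e_0,\dots,e_r$. At the position of a singleton class, place $\sum_iP_i$. For a larger class, place $\sum_iP_i\otimes e_0e_i'$ at its first position, $\sum_iP_i\otimes e_ie_0'$ at its last, and $\sum_iP_i\otimes e_ie_i'$ at the others. Each operator acts as the identity on the other auxiliary spaces. Their product, compressed to $e_0$ in every auxiliary space, is the required sum. The four kinds of operator have norms at most $m$, $\sqrt m$, $\sqrt m$ and $1$, which proves the claim.

The corresponding sum of traces is therefore at most $Dm^v$ in absolute value. In the scalar case $r=m$, $C_i=1$, it equals $m^v$. Thus

$$
\mathrm E\operatorname{tr}Y^{2m}\le D\,\mathrm E\operatorname{tr}(G'G-I_m)^{2m},
$$

where $G$ is $n\times m$ with independent $N(0,1/n)$ entries. The singular values of $G$ are within $(\sqrt m+t)/\sqrt n$ of one with probability at least $1-2e^{-t^2/2}$ (Davidson and Szarek 2001). The right side is hence at most $Dm(C\sqrt{m/n})^{2m}$, and Markov's inequality applies. ∎

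In particular, suppose that the orthogonal projectors onto fixed subspaces $\mathcal V_i$ have a sum of norm at most $m$. Then, with the same probability,

$$
\Big|\sum_ig_i\otimes v_i\Big|^2=\big(1+O(\sqrt{m/n})\big)\sum_i|v_i|^2\quad\text{for all }v_i\in\mathcal V_i. \tag{A.1}
$$

We need some notation. Put $N=\theta^2r$ and $\omega=\theta\sqrt\kappa=\sqrt{N/n}$. Taking traces in Assumption 2 gives $\theta\ge q^{-1/2}$. Hence $\kappa\le n^{1/4}$ and $N=c_0^2n/\kappa^3\ge c_0^2n^{1/4}$.

Identify $\mathbb R^q\otimes\mathbb R^n$ with the $q\times n$ matrices. Let $p_i=\lambda_i\lambda_i'$, and let $\pi_i$ project onto the span of $\{a_j:j\in J_i\}$. The vectors (3.2) form the space

$$
\mathcal N_i=\{Y:(I-p_i)Y(I-\pi_i)=0\}.
$$

Let $s_{ij}=|(I-p_i)\lambda_j|$, so that $s_{ij}=s_{ji}$. When $s_{ij}>0$, put $u_{ij}=(I-p_i)\lambda_j/s_{ij}$ and $\psi_{ij}=u_{ij}\otimes a_j$. Otherwise set both to zero. Finally, put $\lambda\wedge\mu=(\lambda\mu'-\mu\lambda')/\sqrt2$. Then

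$$
\langle\lambda\wedge\mu,\tilde\lambda\wedge\tilde\mu\rangle=(\lambda'\tilde\lambda)(\mu'\tilde\mu)-(\lambda'\tilde\mu)(\mu'\tilde\lambda).
$$

Let $\mathcal E$ be the event on which the following hold.

- **(E1)** $\|A\|^2,\|B\|^2\lesssim\kappa$.
- **(E2)** $\|\Phi'\Phi-I\|\lesssim\omega$.
- **(E3)** $|\sum_ia_i\otimes(\lambda_i\wedge\mu_i)|^2=(1+O(\omega))\sum_i|(I-p_i)\mu_i|^2$ for all $\mu_i\in\mathbb R^q$.
- **(E4)** For each $i$, the Gram matrix of $(a_j)_{j\in J_i}$ is within $O(\omega)$ of $I$ in operator norm.
- **(E5)** For each $i$, the same holds for the family $(\psi_{ij})_{j:\,s_{ij}>0}$.
- **(E6)** $|XB'|\ge|X|/2$ whenever the columns of $X$ satisfy $X_i\in\mathcal N_i$.
- **(E7)** The block matrix $\big((b_i'b_j-1_{i=j})\lambda_j\lambda_i'\big)_{i,j}$ has norm $O(\omega)$.

Property (E1) is the usual bound for Gaussian matrices. Properties (E2)–(E5) are instances of (A.1) with $m=\lceil3N\rceil$. For (E2), take $\mathcal V_j=\mathbb R\lambda_j$. For (E3), take $\mathcal V_j=\lambda_j\wedge\mathbb R^q$. The projection of an antisymmetric $Z$ onto this space has squared norm $2|Z\lambda_j|^2$, and these sum to at most $2N|Z|^2$. For (E4), take $\mathcal V_j=\mathbb R$ if $j\in J_i$ and $\mathcal V_j=0$ otherwise. For (E5), take $\mathcal V_j=\mathbb Ru_{ij}$ and note that

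$$
\Big\|\sum_ju_{ij}u_{ij}'\Big\|\le|J_i|+\frac N{1-\theta^2}\le3N.
$$

For (E6), condition on an $A$ that satisfies (E1) and (E4). The projector onto $\mathcal N_i$ is at most $p_i\otimes I+I\otimes\pi_i$. As the neighbour relation is symmetric,

$$
\sum_i\pi_i\preceq2\sum_i\sum_{j\in J_i}a_ja_j'\preceq2NAA'.
$$

So (A.1) applies to the vectors $b_i$ with $m=O(N\kappa)$, and the relative error $O(\theta\kappa)$ is small.

For (E7), use Lemma 4 with $C_i=[\lambda_i\otimes I_q,\ I_q\otimes\lambda_i]/\sqrt2$. Since $(\lambda_i'\otimes I_q)(I_q\otimes\lambda_j)=\lambda_j\lambda_i'$, the matrix in (E7) is twice a submatrix of $Y$.

We have used $O(r)$ estimates, each failing with probability $O(e^{-N})$. This gives the stated probability of $\mathcal E$.

The first claim of Lemma 2 follows from (E2). For the second,

$$
\hat M-M_*=\sum_{i,j}\sigma_i\sigma_j(b_i'b_j-1_{i=j})\,(\lambda_j\lambda_i')\otimes(a_ia_j').
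$$

Up to the order of the tensor factors, this is the matrix in (E7) multiplied on the left by $A\Sigma\otimes I_q$ and on the right by its transpose. Its norm is $O(\kappa\omega)=O(\theta\kappa^{3/2})$. ∎

### A.3 Proof of Proposition 2

Put $\rho=|\Pi^\perp\Delta\Pi^\perp|$ and $\Delta_0=\Delta-\Pi^\perp\Delta\Pi^\perp$. Since $\Gamma$ preserves the Frobenius norm and fixes $\Delta$, we have $|\Delta_0-\Delta_0^\Gamma|\le2\rho$. We can write

$$
\Delta_0=U\Phi'+\Phi U',\qquad U=X+\Phi\Xi,
$$

where the symmetric part of the $r\times r$ matrix $\Xi$ is determined by $\Pi\Delta\Pi$ and its antisymmetric part is free.

View the columns $U_i$ and $X_i$ as $q\times n$ matrices, and put $y_i=(I-p_i)U_i$. Choose the antisymmetric part of $\Xi$ to minimize $|y|^2=\sum_i|y_i|^2$. The first-order condition says that $\langle y_i,\phi_j\rangle$ is symmetric in $i$ and $j$. Define

$$
z_{ij}=\langle y_i,\psi_{ij}\rangle=u_{ij}'y_ia_j.
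$$

Because $\langle y_i,\phi_j\rangle=s_{ij}z_{ij}$, and $z_{ij}=0$ when $s_{ij}=0$, we obtain $z_{ij}=z_{ji}$.

*Step 1: a lower bound for $\rho$.* For $k,l\le n$, let $\Psi_{kl}=\sum_i(a_i)_k\,\lambda_i\wedge(y_ie_l)$. The $(k,l)$ entry of block $(s,t)$ of $\Delta_0-\Delta_0^\Gamma$ is $\sqrt2(\Psi_{kl}-\Psi_{lk})_{st}$. With $v_{ij}=\lambda_i\wedge(y_ia_j)$, it follows that

$$
\rho^2\ge\tfrac14|\Delta_0-\Delta_0^\Gamma|^2=\sum_{k,l}|\Psi_{kl}|^2-\sum_{i,j}\langle v_{ij},v_{ji}\rangle. \tag{A.2}
$$

By (E3), applied for each $l$, the first sum is at least $(1-C\omega)|y|^2$.

Suppose $j\in J_i$. If $s_{ij}>0$, the components of $v_{ij}$ and $v_{ji}$ along the unit vector $\lambda_i\wedge\lambda_j/s_{ij}$ are $z_{ij}$ and $-z_{ij}$. In all cases, therefore, $|v_{ij}-v_{ji}|\ge2|z_{ij}|$, and

$$
\langle v_{ij},v_{ji}\rangle\le\tfrac12\big(|y_ia_j|^2+|y_ja_i|^2\big)-2z_{ij}^2.
$$

By (E4), the first terms on the right sum over all neighbouring pairs to at most $(1+C\omega)\sum_i|y_i\pi_i|^2$.

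Suppose $j\notin J_i$. Then $s_{ij}^2\ge1/2$, and

$$
\langle v_{ij},v_{ji}\rangle=(\lambda_i'\lambda_j)\langle y_ia_j,y_ja_i\rangle-s_{ij}^2z_{ij}^2\le\tfrac\theta2\big(|y_ia_j|^2+|y_ja_i|^2\big)-\tfrac12z_{ij}^2.
$$

By (E1), the first terms on the right sum to $O(\theta\kappa|y|^2)$. Inserting these bounds in (A.2) and using $\omega\le\theta\kappa$ gives

$$
\sum_i|y_i(I-\pi_i)|^2+\tfrac12|z|^2\le\rho^2+C\theta\kappa|y|^2. \tag{A.3}
$$

*Step 2: the columns of $X$ are close to the spaces $\mathcal N_i$.* With $\xi_{ij}=s_{ij}\Xi_{ji}$,

$$
y_i=(I-p_i)X_i+\sum_j\xi_{ij}\psi_{ij}. \tag{A.4}
$$

The part of $y_i$ orthogonal to all the $\psi_{ij}$ thus has norm at most $|X_i|$. By (E5), the part in their span has squared norm $O(\sum_jz_{ij}^2)$. Hence $|y|^2\lesssim|X|^2+|z|^2$. Since $\theta\kappa$ is small, (A.3) now gives $|y|\lesssim|X|+\rho$. By (A.4) and (E5), also $|\xi|\lesssim|X|+\rho$.

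Put $\zeta=\rho+\sqrt{\theta\kappa}\,|X|$. The right side of (A.3) is then $O(\zeta^2)$.

For $j\notin J_i$, we have $s_{ij}\psi_{ij}=\phi_j-(\lambda_i'\lambda_j)\lambda_i\otimes a_j$. As $X_i$ is orthogonal to $\phi_j$, this gives $|\langle X_i,\psi_{ij}\rangle|\le2\theta|X_ia_j|$. Take inner products of (A.4) with these $\psi_{ij}$, and use (E1) and (E5) to obtain

$$
\Big(\sum_i\sum_{j\notin J_i}\xi_{ij}^2\Big)^{1/2}\lesssim|z|+\omega|X|+\omega|\xi|\lesssim\zeta.
$$

Now multiply (A.4) on the right by $I-\pi_i$. This removes the terms with $j\in J_i$, so (A.3) and (E5) yield

$$
\sum_i|(I-p_i)X_i(I-\pi_i)|^2\lesssim\zeta^2.
$$

Thus $X=X^{(1)}+X^{(2)}$, where $X^{(1)}_i\in\mathcal N_i$ and $|X^{(2)}|\lesssim\zeta$.

*Step 3: the linear restrictions.* The columns of $X^{(1)}\Sigma^{-1}$ also lie in the spaces $\mathcal N_i$. By (E6) and (E1),

$$
|X^{(1)}|\lesssim|X^{(1)}\Sigma^{-1}B'|\lesssim|X\Sigma^{-1}B'|+\sqrt\kappa\,\zeta.
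$$

Consequently,

$$
|X|\lesssim|X\Sigma^{-1}B'|+\sqrt\kappa\,\rho+\kappa\sqrt\theta\,|X|.
$$

Since $\kappa\sqrt\theta=\sqrt{c_0}$, the last term can be absorbed into the left side. ∎

### A.4 Proof of Proposition 3

The input error changes $\hat M$ by $O(\sqrt\kappa\,\eta)$ in Frobenius norm. Together with Lemma 2 and $\theta\kappa^{3/2}=c_0/\sqrt\kappa$, this gives $\|\hat M-M_*\|\le\gamma/2$. The nonzero eigenvalues of $M_*$ are at least $1/5$, so the Davis–Kahan theorem gives $\|\hat\Pi-\Pi\|\lesssim\gamma$.

Hence $\hat\Pi\Phi$ maps $\mathbb R^r$ onto the range of $\hat\Pi$ with singular values in $[c,C]$. The equation $K_*\Phi=0$ therefore has a unique admissible solution, and $\|K_*-\hat\Pi^\perp\|\lesssim\gamma$. In particular,

$$
K_*=K_*\Pi^\perp,\qquad\|K_*\|\le2,\qquad|K_*x|\ge\tfrac12|\Pi^\perp x|\ \text{ for all }x. \tag{A.5}
$$

The pair $(K_*,M_*)$ is feasible in (3.3). Put $\ell_j=|K_j-K_*|$. Since $K_*M_*=0$, the first term of the objective at this pair is $|(K_j-K_*)(M_*-\hat M)|\le\gamma\ell_j$. The second is at most $2\eta$. The computed pair $(K,M)$ thus has objective value at most $\gamma\ell_j+3\eta$.

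Put $L=K-K_*$ and $\Delta=M-M_*$. We have the identity

$$
K_j(M-\hat M)+K\hat M=K_*\Delta+LM_*+(K_j-K_*)(M-\hat M)+L(\hat M-M_*).
$$

It follows that

$$
|K_*\Delta+LM_*|\le\beta,\qquad\beta=2\gamma\ell_j+\gamma|L|+3\eta. \tag{A.6}
$$

Multiplying on the right by $\Pi^\perp$ and using (A.5) gives $|\Pi^\perp\Delta\Pi^\perp|\le2\beta$. Multiplying instead by $\Phi(\Phi'\Phi)^{-1}$ gives

$$
|K_*X+L\Phi\Sigma^2|\lesssim\beta, \tag{A.7}
$$

with $X$ as in (3.1). The second term of the objective shows that

$$
|L\Phi\Sigma B'|=|K\mathbf T|\le|K\tilde{\mathbf T}|+(2+|L|)\eta\lesssim\sqrt\kappa\,\beta.
$$

Multiply (A.7) on the right by $\Sigma^{-1}B'$. By (E1) and (A.5), we get $|X\Sigma^{-1}B'|\lesssim\sqrt\kappa\,\beta$. Proposition 2 then gives $|X|\lesssim\sqrt\kappa\,\beta$.

Finally, $L=L\hat\Pi$, so $|L|\lesssim|L\Phi|$. By (A.7),

$$
|L|\lesssim\sqrt\kappa\,\beta=2c_1\ell_j+c_1|L|+3\sqrt\kappa\,\eta.
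$$

Taking $c_1$ small proves the claim. ∎

### A.5 Proof of Lemma 3

The bound on $R$ follows from $E=\Phi R$ and Lemma 2. Given $(x_t)$, define $\mu_i\in\mathbb R^q$ by $(\mu_i)_t=(Rx_t)_i$. By (E3),

$$
|\mathcal P(x)|^2=2\Big|\sum_ia_i\otimes(\lambda_i\wedge\mu_i)\Big|^2=(2+O(\omega))\sum_i|(I-p_i)\mu_i|^2.
$$

The kernel thus consists of the points with $\mu_i=\alpha_i\lambda_i$, that is, $x_t=R^{-1}\Lambda_t\alpha$ with $\alpha\in\mathbb R^r$. The same formula shows that $|\mathcal P(x)|$ is at least a constant times the distance from $x$ to the kernel. On the kernel, $|x|$ is comparable to $|\alpha|$, which gives the bound on $S$. ∎

### A.6 Proof of Proposition 1

Work on $\mathcal E$, and let $\eta=\varepsilon(\delta/n)^C$ with $C$ large.

The feasible set of (3.3) has polynomially bounded diameter. Within its affine hull, it contains a ball of radius $\gamma/2$ around $(K_*,M_*)$. The objective is Lipschitz with a polynomial constant. The ellipsoid method therefore solves the program to accuracy $\eta$ in time polynomial in $n$ and $\log(1/\eta)$ (Grötschel, Lovász and Schrijver 1988).

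By Proposition 3, $O(\log(n/\eta))$ iterations give $|K_j-K_*|\lesssim\sqrt\kappa\,\eta$. By (A.5), any orthonormal basis of the kernel of $K_j$ is then within $n^{O(1)}\eta$ of an orthonormal basis $E$ of the range of $\Phi$. The singular value gap in Lemma 3 shows that the matrices computed in Step 3 of the algorithm are within $n^{O(1)}\eta$ of matrices $Q_t$ as in that lemma.

Let $g$ and $h$ be standard Gaussian. With probability $1-O(1/n)$, we have $|g|,|h|\le2\sqrt n$ and $|h'\lambda_i|\ge1/(nr)$ for all $i$. Assumption 3 gives $s_{ij}\ge\delta/2$ for $i\neq j$. Given such an $h$, the variable

$$
(g'\lambda_i)(h'\lambda_j)-(g'\lambda_j)(h'\lambda_i)
$$

is thus centred Gaussian with standard deviation at least $\delta/(2nr)$. With probability $1-O(1/n)$, all these variables exceed $\delta/(2n^2r^3)$ in absolute value.

The eigenvalues of (3.5) are then separated by $\delta n^{-O(1)}$. Its eigenvector matrix has bounded condition number, and $\|Q(h)^{-1}\|\le n^{O(1)}$. By the perturbation bound for simple eigenvectors (Stewart and Sun 1990, Chapter V), the computed unit eigenvectors have error $(n/\delta)^{O(1)}\eta$, up to sign and ordering.

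Step 5 therefore obtains the vectors $\pm\phi_i/|\phi_i|$ with an error of the same form. Passing to a nearest rank-one matrix at most doubles this error. The least squares problem in Step 6 is well conditioned by Lemma 2, and its exact solution gives the terms $\sigma_i\phi_ib_i'$. All terms are thus recovered with error $(n/\delta)^{O(1)}\eta$, which is at most $\varepsilon$ when $C$ is large. ∎

### A.7 Proof of Proposition 4

For part 1, let $A$ and $B$ be the first and second groups of $n$ rows of $W$. The corresponding off-diagonal blocks of the matrices $W\Sigma\Lambda_tW'$ form an instance of (2.1). Proposition 1 gives the directions of the $\phi_i$ to any required accuracy.

The first $n$ rows of these matrices stack to $\Phi\Sigma W'$. Least squares therefore gives the terms $\sigma_i\lambda_i\otimes a_i\otimes w_i$, and hence the directions of the $w_i$. With the stated probability, all $|a_i|$ and $|w_i|$ lie in $[c,C]$.

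The lengths $|w_i|$ are found from the linear system

$$
\Omega_0=\sum_i|w_i|^2\,\frac{w_iw_i'}{|w_i|^2}.
$$

This system is well conditioned. Indeed, (E6) with $X_i=t_ie_1\otimes a_i$ gives $|A\operatorname{diag}(t)B'|\ge c|t|$. Once $\pm w_i$ is known, so is $a_i\otimes w_i$, and the recovered term determines $\sigma_i\lambda_i$.

For part 2, draw an independent $d\times r$ matrix $G$ with independent $N(0,1/n)$ entries, and put $\Omega_0=GG'$. By the polar decomposition of a Gaussian matrix, $W=\Omega_0^{1/2}V'$ has the same distribution as $G$. Multiplying the given matrices on both sides by $\Omega_0^{1/2}$ produces an instance of part 1. The matrix $\Omega_0$ has a polynomially bounded inverse with probability $1-O(1/n)$. We thus recover $V$ and the matrices $\Sigma\Lambda_t$, up to the ordering and signs of the $r$ coordinates. Complete $V$ to an orthogonal matrix $O$. The matrices $O'\Sigma\Lambda_tO$ are symmetric, commute, and have the given matrices as their upper left blocks. ∎

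## Appendix B The algorithm

The input consists of the observed slices and the numbers $r$, $\delta$ and $\varepsilon$.

0. Set $\kappa=r/n$, $\gamma=c_1/\sqrt\kappa$ and $\eta=\varepsilon(\delta/n)^C$.
1. Stack the slices into $\tilde{\mathbf T}$. Compute $\hat M=(\tilde{\mathbf T}\tilde{\mathbf T}')^\Gamma$ and the projector $\hat\Pi$ onto its $r$ leading eigenvectors.
2. Starting from $K_0=\hat\Pi^\perp$, solve (3.3) to accuracy $\eta$ for $O(\log(n/\eta))$ iterations. Let $\tilde E$ be an orthonormal basis of the kernel of the last iterate.
3. Form the map (3.4) from $\tilde E$. Arrange the right singular vectors of its $r$ smallest singular values into blocks $\tilde Q_1,\dots,\tilde Q_q$.
4. Draw independent standard Gaussian $g,h\in\mathbb R^q$. Compute the eigenvectors $v_1,\dots,v_r$ of $\tilde Q(g)\tilde Q(h)^{-1}$.
5. Normalize each $\tilde Ev_i$ and view it as a $q\times n$ matrix. Let $\tilde\phi_i$ be its best rank-one approximation.
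6. Find $\tilde b_1,\dots,\tilde b_r$ minimizing $|\tilde{\mathbf T}-\sum_i\tilde\phi_i\tilde b_i'|$, and return the tensors $\tilde\phi_i\otimes\tilde b_i$.
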